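\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{example}[subsection]{Example}
\newtheorem{examples}[subsection]{Examples}
\newtheorem{remark}[subsection]{Remark}
\newenvironment{demo}[1]{\par\smallskip\noindent{\bf #1.}}{\par\smallskip}
\numberwithin{equation}{subsection}
\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\cD{\mathcal{D}}
\def\cU{\mathcal{U}}
\def\al{\alpha}
\def\be{\beta}
\def\ga{\gamma}
\def\de{\delta}
\def\ep{\epsilon}
\def\la{\lambda}
\def\si{\sigma}
\def\Ga{\Gamma}

\title{Fourier restriction to convex curves and to definable curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
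\keywords{Fourier restriction, affine arclength, convex curves, o-minimality}
\subjclass[2020]{42B10, 41A50, 03C64}

\begin{document}

\begin{abstract}
We prove that the Fourier extension operator of a convex $C^d$ curve in $\R^d$, $d\ge 3$, equipped with affine arclength, maps $L^{q_d}$ to $L^{q_d,\infty}$, where $q_d=(d^2+d+2)/2$. The bound depends only on $d$, and no finite type condition is imposed. This yields the restriction theorem in the optimal range and extends Sj\"olin's theorem on convex plane curves to all dimensions. We deduce the same estimates for every curve definable in an o-minimal structure, uniformly in definable families. In particular, they hold for infinitely flat definable curves, and we obtain the endpoint case of Stovall's theorem on polynomial curves.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{torsion} of a $C^d$ curve $\ga:I\to\R^d$ is $L_\ga=\det(\ga',\ldots,\ga^{(d)})$. Its \emph{affine arclength} and its \emph{extension operator} are
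\[
d\mu_\ga=|L_\ga|^{\frac{2}{d(d+1)}}\,dt,\qquad
E_\ga f(x)=\int_I e^{i\langle x,\ga(t)\rangle}f(t)\,d\mu_\ga(t).
\]
Put $q_d=(d^2+d+2)/2$. The affine restriction problem asks for which curves
\begin{equation}\tag{R}\label{R}
\|E_\ga f\|_{L^q(\R^d)}\le C\,\|f\|_{L^p(\mu_\ga)},\qquad q=\tfrac{d(d+1)}{2}\,p',\quad q>q_d,
\end{equation}
and to what extent $C$ is independent of the curve. This range cannot be enlarged. For $d\ge3$ one may also ask for the endpoint estimate
\begin{equation}\tag{W}\label{W}
\|E_\ga f\|_{L^{q_d,\infty}(\R^d)}\le C\,\|f\|_{L^{q_d}(\mu_\ga)},
\end{equation}
which implies \eqref{R} by interpolation.

In the plane, Sj\"olin \cite{Sjolin74} proved \eqref{R} for convex $C^2$ curves, with a uniform constant. He also showed that it fails for certain $C^\infty$ curves whose curvature changes sign infinitely often. For $d\ge 3$, Drury \cite{Drury85} proved \eqref{R} for smooth compact arcs with non-vanishing torsion, after work of Prestini \cite{Prestini78} and Christ \cite{Christ85}. Bak, Oberlin, and Seeger \cite{BOS09} proved \eqref{W} for such arcs.

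The study of degenerate curves with affine arclength was taken up by Drury and Marshall \cite{DM85}. Estimate \eqref{R} is known for monomial curves \cite{BOS09}, locally for curves of finite type \cite{DMu13}, and for some flat curves of the special form $(t,\ldots,t^{d-1},\phi(t))$ \cite{BOS08}. Stovall \cite{Stovall16} proved it for polynomial curves, uniformly for bounded degree, building on Dendrinos and Wright \cite{DW10}. The endpoint \eqref{W} is known for monomial curves and for polynomial curves of the special form above \cite{BOS13}. As far as we know, Sj\"olin's theorem has not been extended to any dimension $d\ge3$, and \eqref{W} has remained open for general polynomial curves.

A curve in $\R^d$ is called \emph{convex} if it meets each hyperplane at most $d$ times. We prove that \eqref{W} and \eqref{R} hold for all convex $C^d$ curves, $d\ge 3$, with constants that do not depend on the curve (theorem \ref{main}). Consequently, they hold for all curves definable in an o-minimal structure on $(\R,+,\cdot)$, uniformly in definable families (theorem \ref{definable}). The torsion may vanish to infinite order, and the curve may be unbounded. For polynomial curves of degree $N$ we get \eqref{W} with a constant that is linear in $N$ (corollary \ref{poly}).

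The use of definability is suggested by Rainer's paper \cite{Rainer11} on the roots of hyperbolic polynomials. There, too, the positive results required finite order of vanishing and the counter-examples oscillated. Rainer showed that flatness is harmless once oscillation is excluded: a definable function is piecewise monotone, together with its derivatives, so that its size controls the size of its derivatives. We use definability to exclude oscillation of the Wronskians of a curve (lemma \ref{defcheb}). Where they have no zeros, we prove a bound for affine arclength (lemma \ref{iso}) and then a lower bound for the volume of inscribed simplices (proposition \ref{volume}), neither of which involves an order of vanishing. O-minimality has been used for oscillatory integrals before, in a different way, in \cite{BGZZ21}.

The lower bound takes the place of the geometric inequality of \cite{DW10}. It involves only the gaps between consecutive points, and we use it only on separated arcs. We then reduce \eqref{W} to separated arcs without any loss (lemma \ref{select} and proposition \ref{level}). This step is related to the multilinear reduction of Bourgain and Guth \cite{BG11}, which was applied to curves by Ham and Lee \cite{HL14}, and it uses partitions of equal mass as in Christ and Kiselev \cite{CK01}. Drury's induction on offspring curves is not needed.

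The hypothesis $d\ge3$ is necessary, since \eqref{W} fails for the circle \cite{BCSS89}. We do not treat surfaces, or convolution with $\mu_\ga$.

\section{Chebyshev spaces, convexity, and definability}

Throughout, $A\lesssim B$ means $A\le CB$ with $C$ depending only on the dimension. Functions and curves are defined on intervals with non-empty interior.

\subsection{Wronskians}\label{wronski}
Let $T$ be an interval. For $u_1,\ldots,u_k\in C^{k-1}(T)$ we write $W(u_1,\ldots,u_k)=\det(u_i^{(j-1)})_{i,j}$. Multiplying all $u_i$ by a function $h\in C^{k-1}(T)$ multiplies $W$ by $h^k$. So, if $u_1$ has no zeros and $k\ge2$,
\begin{equation}\label{red}
W(u_1,\ldots,u_k)=u_1^k\,W\big((u_2/u_1)',\ldots,(u_k/u_1)'\big).
\end{equation}

An $n$-dimensional space $\cU\subseteq C^{n-1}(T)$ of real functions is a \emph{Chebyshev space} if it has a basis $u_1,\ldots,u_n$ such that $W(u_1,\ldots,u_k)$ has no zeros for $1\le k\le n$. We call this a \emph{Chebyshev basis}. (These are the extended complete Chebyshev systems of \cite{KS66}.) The property is preserved by restriction to subintervals and by multiplication with a $C^{n-1}$ function without zeros. If $n\ge2$, then \eqref{red} shows that the \emph{reduced space}
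\[
\cU':=\{(u/u_1)':u\in\cU\}
\]
is a Chebyshev space of dimension $n-1$.

\begin{lemma}[P\'olya \cite{Polya22}]\label{zeros}
A non-zero element of an $n$-dimensional Chebyshev space has at most $n-1$ zeros. Hence, for any basis $b_1,\ldots,b_n$, the determinant $\det(b_i(t_j))$ is non-zero and of constant sign on the set $\{t_1<\cdots<t_n\}$.
\end{lemma}

\begin{demo}{Proof}
A non-zero multiple of $u_1$ has no zeros. For any other $u\ne 0$, the function $(u/u_1)'$ has at most $n-2$ zeros, by induction, and Rolle's theorem applies.
\qed\end{demo}

\begin{lemma}[Splitting lemma]\label{split}
Let $\cU$ be an $n$-dimensional Chebyshev space on $T$ and $0\ne u\in\cU$. There is a set $Z$ of at most $n(n-1)/2$ points such that, on each component of $T\setminus Z$, the space $\cU$ has a Chebyshev basis whose first element is $u$.
\end{lemma}

\begin{demo}{Proof}
We use induction on $n$. If $u$ is a multiple of $u_1$, take $Z=\emptyset$. Otherwise apply the induction hypothesis to $(u/u_1)'\in\cU'$, and add the zeros of $u$ to the resulting set. This gives at most $(n-1)(n-2)/2+n-1$ points.

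On each component of the complement, $\cU'$ has a Chebyshev basis of the form $(u/u_1)',(v_3/u_1)',\ldots,(v_n/u_1)'$ with $v_j\in\cU$. By \eqref{red}, $u_1,u,v_3,\ldots,v_n$ is a Chebyshev basis of $\cU$. Since $u$ has no zeros there, so is $u,u_1,v_3,\ldots,v_n$.
\qed\end{demo}

\subsection{Convex curves}\label{convex}
A curve $\ga:T\to\R^d$ is \emph{convex} if $\ga^{-1}(H)$ has at most $d$ points for each affine hyperplane $H$. We call $\ga\in C^d(T,\R^d)$ a \emph{Chebyshev curve} if $\ga_1',\ldots,\ga_d'$ is a basis of a Chebyshev space. In that case $L_\ga=W(\ga_1',\ldots,\ga_d')$ has no zeros. Moreover, $1,\ga_1,\ldots,\ga_d$ span a Chebyshev space, by \eqref{red}, and so $\ga$ is convex, by lemma \ref{zeros}.

The next lemma is a partial converse. The smoothing in its proof is classical, see \cite{KS66}.

\begin{lemma}\label{approx}
Let $I$ be an open interval, $\ga\in C^d(I,\R^d)$ convex, and $T\subseteq I$ a compact interval. Then $\ga|_T$ is the limit in $C^d(T)$ of curves $\ga_\ep$, $\ep\searrow0$, with the following property: after removing at most $d(d+1)/2$ points from $T$, $\ga_\ep$ is a Chebyshev curve on each remaining interval.
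\end{lemma}

\begin{demo}{Proof}
The span $\cU$ of $1,\ga_1,\ldots,\ga_d$ has dimension $d+1$, and its non-zero elements have at most $d$ zeros. Choose a compact interval $T_1\subseteq I$ containing $T$ in its interior, and distinct points $s_1,\ldots,s_d\in I\setminus T_1$. For $1\le k\le d+1$, let $\cU_k$ consist of the $u\in\cU$ that vanish at $s_1,\ldots,s_{d+1-k}$. Then $\dim\cU_k=k$, and the non-zero elements of $\cU_k$ have at most $k-1$ zeros in $T_1$. Choose $u_1,\ldots,u_{d+1}$ such that $u_1,\ldots,u_k$ span $\cU_k$ for all $k$. Then $\det(u_i(\tau_j))_{i,j\le k}$ is non-zero and of constant sign for $\tau_1<\cdots<\tau_k$ in $T_1$.

Let $G_\ep(t)=(2\pi\ep)^{-1/2}e^{-t^2/(2\ep)}$ and $u^\ep(t)=\int_{T_1}G_\ep(t-\tau)u(\tau)\,d\tau$. Then $u^\ep\to u$ in $C^d(T)$ for each $u\in\cU$. The derivative $\partial_t^jG_\ep(t-\tau)$ equals $G_\ep(t-\tau)$ times a polynomial in $\tau$ of degree $j$ with leading coefficient $\ep^{-j}$. By the Cauchy--Binet formula, $W(u_1^\ep,\ldots,u_k^\ep)(t)$ equals
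\[
\ep^{-k(k-1)/2}\int_{\tau_1<\cdots<\tau_k}\ \prod_jG_\ep(t-\tau_j)\prod_{i<j}(\tau_j-\tau_i)\,\det(u_i(\tau_j))\,d\tau\ \ne\ 0 .
\]
So the functions $u^\ep$, $u\in\cU$, form a Chebyshev space of dimension $d+1$. The smoothing $1^\ep$ of the constant $1$ is positive. Put $\ga_\ep:=(\ga_1^\ep,\ldots,\ga_d^\ep)/1^\ep$. Then $\ga_\ep\to\ga$ in $C^d(T)$, and $1$ together with the components of $\ga_\ep$ spans a Chebyshev space. Apply the splitting lemma \ref{split} with $u=1$, and use \eqref{red}.
\qed\end{demo}

\subsection{Definable curves}
Fix an o-minimal structure on $(\R,+,\cdot)$; \emph{definable} refers to this structure. We need the following facts from \cite{vdD98}. A definable function on an interval is $C^d$ outside a finite set. The derivatives of the members of a definable family of functions, and the sets where they exist and are continuous, again form definable families. The members of a definable family of subsets of $\R$ are unions of a bounded number of points and intervals.

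A \emph{definable family of curves} is a definable map $(a,t)\mapsto\ga_a(t)\in\R^d$ on a subset of $\R^m\times\R$ whose non-empty fibers $I_a$ are open intervals. The measure $\mu_{\ga_a}$ and the operator $E_{\ga_a}$ are defined by ignoring the finitely many points near which $\ga_a$ is not $C^d$.

\begin{lemma}\label{defcheb}
For each definable family of curves there is an $N\in\N$ with the following property. After removing at most $N$ points from $I_a$, on each remaining interval $\ga_a$ is $C^d$, and either its torsion vanishes identically or it is a Chebyshev curve.
\end{lemma}

\begin{demo}{Proof}
Write $\ga=\ga_a$ and $L_k=W(\ga_1',\ldots,\ga_k')$. After removing a bounded number of points, on each remaining interval $\ga$ is $C^d$ and each $L_k$ either has no zeros or vanishes identically. If no $L_k$ vanishes identically, then $\ga$ is a Chebyshev curve there.

Otherwise let $k$ be minimal with $L_k=0$. If $k=1$, then $\ga_1'=0$. If $k>1$, then $\ga_1',\ldots,\ga_{k-1}'$ is a fundamental system of the regular linear equation $W(\ga_1',\ldots,\ga_{k-1}',y)=0$, and $\ga_k'$ is a solution. In both cases $\ga_1',\ldots,\ga_d'$ are linearly dependent, and $L_\ga=0$.
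\qed\end{demo}

\section{Affine arclength and volume}

The following lemma is an inequality of affine isoperimetric type; compare Oberlin \cite{Oberlin03}. As in \cite[2.2]{Rainer11}, a derivative is controlled by the size of the function, because there are few intervals of monotonicity.

\begin{lemma}\label{iso}
Let $b_1,\ldots,b_k$ be any basis of a Chebyshev space on a compact interval $T$. Then
\[
\Big(\int_T|W(b_1,\ldots,b_k)|^{\frac2{k(k+1)}}\,dt\Big)^{\frac{k(k+1)}2}\lesssim\prod_{i=1}^k\int_T|b_i|\,dt .
\]
\end{lemma}

\begin{demo}{Proof}
We use induction on $k$. The case $k=1$ is trivial. Let $k\ge2$. By homogeneity we may assume that $\int_T|b_i|\,dt=1$ for all $i$.

Let $u_1=\sum\al_ib_i$ be the first element of a Chebyshev basis. After rescaling $u_1$ and reordering the $b_i$, we have $\al_1=1\ge|\al_i|$ for all $i$. Put $d\nu=|u_1|\,dt$ and $h_i=b_i/u_1$ for $2\le i\le k$. Then $\nu(T)\le k$ and $\int|h_i|\,d\nu=1$. The $h_i'$ form a basis of the reduced space, and \eqref{red} gives
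\[
W(b_1,\ldots,b_k)=W(u_1,b_2,\ldots,b_k)=u_1^k\,W(h_2',\ldots,h_k').
\]
By lemma \ref{zeros}, $h_i'$ has at most $k-2$ zeros. So $T$ splits into at most $k-1$ intervals on which $h_i$ is strictly monotone.

Let $h=\max_i|h_i|$, $S_0=\{h\le1\}$, and $S_n=\{2^{n-1}<h\le2^n\}$ for $n\ge1$. Then $\nu(S_n)\le2k\,2^{-n}$. Up to a finite set, $S_n$ is a union of at most $4k^2$ intervals. Let $S$ be the closure of one of them. By piecewise monotonicity, $\int_S|h_i'|\,dt\le(k-1)2^{n+1}$. So the induction hypothesis yields
\[
\int_S|W(h_2',\ldots,h_k')|^{\frac2{k(k-1)}}\,dt\lesssim2^{2n/k}.
\]
By H\"older's inequality with the exponents $\frac{k+1}2$ and $\frac{k+1}{k-1}$,
\[
\int_S|W(b_1,\ldots,b_k)|^{\frac2{k(k+1)}}\,dt\lesssim\nu(S)^{\frac2{k+1}}\,\big(2^{2n/k}\big)^{\frac{k-1}{k+1}}\lesssim2^{-\frac{2n}{k(k+1)}}.
\]
Summing over $S$ and $n$ completes the proof.
\qed\end{demo}

\begin{proposition}\label{volume}
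Let $\Ga:T\to\R^k$ be a Chebyshev curve and let $t_0<\cdots<t_k$ be points of $T$. Then
\[
\big|\det\big(\Ga(t_1)-\Ga(t_0),\ldots,\Ga(t_k)-\Ga(t_{k-1})\big)\big|\gtrsim\prod_{j=1}^k\mu_\Ga([t_{j-1},t_j])^{\frac{k+1}2}.
\]
\end{proposition}

\begin{demo}{Proof}
Let $T_j=[t_{j-1},t_j]$ and $\Delta(s)=\det(\Ga'(s_1),\ldots,\Ga'(s_k))$. The determinant in the statement is the integral of $\Delta$ over $T_1\times\cdots\times T_k$. So it is non-zero, by lemma \ref{zeros}. If $\Ga$ is replaced by $A\Ga$ with $A\in GL_k(\R)$, both sides are multiplied by $|\det A|$. We may therefore assume that the components $b_i$ of $\Ga'$ satisfy
\begin{equation}\label{norm}
\int_{T_j}b_i\,dt=\de_{ij}.
\end{equation}
Then $\Delta\ge0$ on $T_1\times\cdots\times T_k$, and we must show that $\prod_j\mu_\Ga(T_j)\lesssim1$. Put $B_{ij}=\int_{T_j}|b_i|\,dt$. By lemma \ref{iso}, $\mu_\Ga(T_j)^{k(k+1)/2}\lesssim\prod_iB_{ij}$ for each $j$. So the following claim suffices.

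\begin{claim*}
$B_{ii}=1$, and $B_{ij}B_{ji}\le4$ for $i\ne j$.
\end{claim*}

By \eqref{norm}, $b_i$ has a zero in the interior of each $T_j$ with $j\ne i$. By lemma \ref{zeros}, it has no further zeros. So $b_i>0$ on $T_i$, and $B_{ii}=1$.

Let $i\ne j$. Fix $s_i=s\in T_i$ and $s_j=s'\in T_j$, and integrate $\Delta\ge0$ over $s_l\in T_l$ for all $l\ne i,j$. By \eqref{norm}, we obtain
\[
b_i(s)\,b_j(s')-b_j(s)\,b_i(s')\ge0 .
\]
Since $b_i(s)b_j(s')>0$, the positive parts satisfy $b_j^+(s)\,b_i^+(s')\le b_i(s)\,b_j(s')$. Again by \eqref{norm}, $\int_{T_j}b_i^+\,dt=B_{ij}/2$. Integration over $T_i\times T_j$ gives $B_{ij}B_{ji}/4\le1$.
\qed\end{demo}

\begin{example}
The product over consecutive gaps cannot be replaced by the Vandermonde product $\prod_{i<j}\mu_\Ga([t_i,t_j])$. Let $\Ga(t)=(t,t^{3/2})$, $t>0$, and $(t_0,t_1,t_2)=(\ep,2\ep,1)$. As $\ep\searrow0$, the determinant is comparable to $\ep$, while the Vandermonde product is comparable to $\ep^{5/6}$.
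\end{example}

\section{Level sets of the extension operator}

\subsection{}\label{setting}
In this section $d\ge3$, $T$ is a compact interval, and $\ga:T\to\R^d$ is a Chebyshev curve. We write $\mu=\mu_\ga$ and $E=E_\ga$. A linear change of coordinates of determinant $\pm1$ affects neither $\mu$ nor the distribution functions of the $Ef$. So we may assume that $\ga_1',\ldots,\ga_d'$ is a Chebyshev basis. By \eqref{red}, the curve of tangent directions
\[
\Ga:=(\ga_2'/\ga_1',\ldots,\ga_d'/\ga_1')
\]
is a Chebyshev curve in $\R^{d-1}$, and
\begin{equation}\label{tors}
L_\ga=(\ga_1')^d\,L_\Ga .
\end{equation}

We shall measure the lengths of arcs by $\mu_\Ga$, and the mass of functions by $\mu$. The map $\si(t):=\mu_\Ga(T\cap(-\infty,t])$ is an increasing homeomorphism of $T$ onto $[0,\mu_\Ga(T)]$. For $J\subseteq\R$ we put
\[
E_Jf:=E(f\cdot1_{\si^{-1}(J)}).
\]

The next lemma combines proposition \ref{volume} with the usual change of variables and the Hausdorff--Young inequality, as in \cite{Prestini78}, \cite{Christ85}.

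\begin{lemma}\label{multi}
Let $J_1,\ldots,J_d\subseteq\R$ be bounded intervals, ordered from left to right, with $\operatorname{dist}(J_j,J_{j+1})\ge\de_j>0$. If $f_1,\ldots,f_d$ are measurable and $|f_j|\le1$, then
\[
\int_{\R^d}\prod_{j=1}^d|E_{J_j}f_j|^{\frac{d+1}2}\,dx\lesssim\prod_{j=1}^d|J_j|^{\frac{d-1}2}\prod_{j=1}^{d-1}\de_j^{-\frac d2}.
\]
\end{lemma}

\begin{demo}{Proof}
Let $Q=\prod_j\si^{-1}(J_j)$; we may assume that $Q$ has interior points. Consider $\Phi(t)=\ga(t_1)+\cdots+\ga(t_d)$ on $Q$. For $s,t\in Q$ we have $\Phi(t)-\Phi(s)=\sum_j(t_j-s_j)v_j$, where $v_j=\int_0^1\ga'(s_j+\theta(t_j-s_j))\,d\theta$. By lemma \ref{zeros}, $\det(v_1,\ldots,v_d)$ is an average of non-zero numbers of the same sign. So $\Phi$ is injective. Its Jacobian is
\[
|\det D\Phi(t)|=V(t)\prod_j|\ga_1'(t_j)|,
\]
where $V(t)=|\det(\Ga(t_2)-\Ga(t_1),\ldots,\Ga(t_d)-\Ga(t_{d-1}))|$. By proposition \ref{volume} with $k=d-1$, we have $V\gtrsim\prod_j\de_j^{d/2}$ on $Q$.

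Let $w=|L_\ga|^{2/(d(d+1))}$. Then $\prod_jE_{J_j}f_j(x)=\int e^{i\langle x,\xi\rangle}F(\xi)\,d\xi$, where $F$ vanishes outside $\Phi(Q)$ and
\[
F(\Phi(t))=|\det D\Phi(t)|^{-1}\prod_jf_j(t_j)w(t_j).
\]
Let $r=\frac{d+1}{d-1}$. Then $r'=\frac{d+1}2$, and $1<r\le2$ because $d\ge3$. By \eqref{tors},
\[
w^r\,|\ga_1'|^{1-r}=|L_\ga|^{\frac2{d(d-1)}}\,|\ga_1'|^{-\frac2{d-1}}=|L_\Ga|^{\frac2{d(d-1)}},
\]
which is the density of $\mu_\Ga$. Therefore
\[
\int|F|^r\,d\xi\le\int_QV^{-\frac2{d-1}}\,d\mu_\Ga(t_1)\cdots d\mu_\Ga(t_d)\lesssim\prod_{j=1}^d|J_j|\prod_{j=1}^{d-1}\de_j^{-\frac d{d-1}}.
\]
Since $r'/r=\frac{d-1}2$, the assertion follows from the Hausdorff--Young inequality.
\qed\end{demo}

\subsection{The pieces of a dyadic interval}\label{pieces}
Dyadic intervals are those of the form $[2^kj,2^k(j+1))$ with $j,k\in\Z$. Let $D=[a,b)$ be dyadic, $\rho=b-a$, and
\[
D^{(l)}:=[a-2^l\rho,\,b+2^l\rho),\qquad l\ge0 .
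\]
The \emph{pieces of $D$ of level $0$} are $D$ and the two components of $D^{(0)}\setminus D$. For $l\ge1$, we cut the two components of $D^{(l)}\setminus D^{(l-1)}$ at the endpoints of all dyadic intervals that contain $D$. The resulting half-open intervals are the \emph{pieces of $D$ of level $l$}. We have:
\begin{enumerate}
\item[(P1)] The pieces of $D$ partition $\R$, and there are at most four of each level.
\item[(P2)] Each dyadic interval containing $D$ is a union of pieces of $D$.
\item[(P3)] A piece of level $l$ has length at most $2^l\rho$ and lies in $D^{(l)}$. If $l\ge1$, it is disjoint from $D^{(l-1)}$.
\end{enumerate}
To see (P1) and (P2), let $b_i$ be the right endpoint of the dyadic interval of length $2^i\rho$ that contains $D$. Then $0\le b_i-b<2^i\rho$ and $b_{i+1}-b_i\in\{0,2^i\rho\}$. So each non-zero value of $b_i-b$ is at least $\rho$ and more than twice the preceding value. The same holds for the left endpoints. Hence no endpoint lies in the interior of a piece of level $0$, and each component of $D^{(l)}\setminus D^{(l-1)}$ is cut at most once.

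\begin{lemma}[Selection lemma]\label{select}
Let $g\in L^1(\mu)$, $\be>0$, $M\in\N_{>0}$, and $\eta=4^{-M}\be/8$. There is a family $\cD$ of at most $\eta^{-1}\|g\|_{L^1(\mu)}$ dyadic intervals with the following property. If $|Eg(x)|>\be$, then there are $D\in\cD$ and pairwise disjoint sets $A_1,\ldots,A_M\subseteq\R\setminus D$, each a union of pieces of $D$, such that
\[
|E_Dg(x)|>\eta\qquad\text{and}\qquad|E_{A_j}g(x)|>\eta\quad(1\le j\le M).
\]
\end{lemma}

\begin{demo}{Proof}
Call $\int_{\si^{-1}(J)}|g|\,d\mu$ the \emph{mass} of $J\subseteq\R$. Points have mass $0$. For each integer $i\ge1$ with $i\eta\le\|g\|_{L^1(\mu)}$, choose $p_i$ such that $(-\infty,p_i)$ has mass $i\eta$. Let $P=\{p_1<p_2<\cdots\}$. An interval that contains no point of $P$ has mass at most $\eta$.

Let $\cD$ consist of the dyadic intervals both of whose halves meet $P$. Each of them is the smallest dyadic interval containing some pair $\{p_i,p_{i+1}\}$. So $\#\cD\le\#P\le\eta^{-1}\|g\|_{L^1(\mu)}$.

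Suppose that $|Eg(x)|>\be$. Choose $\zeta$ with $|\zeta|=1$ and $\zeta Eg(x)=|Eg(x)|$, and put $v(J)=\operatorname{Re}(\zeta E_Jg(x))$. This set function is additive and bounded in modulus by the mass. Let $D_0$ be a dyadic interval containing $\si(T)$, so that $v(D_0)>\be$. Let $D_{k+1}$ be a half of $D_k$ with $v(D_{k+1})\ge v(D_k)/2$. Then $v(D_k)\to0$.

For $0\le j\le M$, let $k_j$ be the least $k$ with $v(D_k)\le4^{-j}\be$. Then $k_j\ge1$, and minimality gives
\[
4^{-j}\be/2<v(D_{k_j})\le4^{-j}\be .
\]
Hence $k_0<\cdots<k_M$. The sets $A_j:=D_{k_{j-1}}\setminus D_{k_j}$, $1\le j\le M$, are disjoint and satisfy $v(A_j)>4^{-j}\be>\eta$.

Moreover, $v(D_{k_M})>4\eta$. So $D_{k_M}$ contains at least two points of $P$. Let $D$ be the smallest dyadic interval containing $P\cap D_{k_M}$. Then $D\in\cD$ and $D\subseteq D_{k_M}$. The set $D_{k_M}\setminus D$ consists of at most two intervals that do not meet $P$. Thus $v(D)>2\eta$. By (P2), each $A_j$ is a union of pieces of $D$.
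\qed\end{demo}

\begin{proposition}\label{level}
Let $f,g$ be measurable functions on $T$ with $|f|\le1$ and $|g|\le1$, and let $\al,\be>0$. Then
\[
\big|\{x\in\R^d:|Ef(x)|>\al,\ |Eg(x)|>\be\}\big|\lesssim\al^{-\frac{d+1}2}\,\be^{-\frac{d^2+1}2}\,\|g\|_{L^1(\mu)}.
\]
\end{proposition}

\begin{demo}{Proof}
Let $\eta$ and $\cD$ be given by lemma \ref{select} for $M=8(d+2)$. Put
\[
\ep=\frac1{2(d+1)},\qquad c=\Big(4\sum_{l\ge0}2^{-\ep l}\Big)^{-1}.
\]
Let $R$ be a piece of level $l$ of some $D\in\cD$. We say that $R$ is \emph{$f$-large at $x$} if $|E_Rf(x)|>c\,2^{-\ep l}\al$, and \emph{$g$-large at $x$} if $|E_Rg(x)|>c\,2^{-\ep l}\eta$.

A \emph{configuration} for $D$ consists of an index $i\in\{1,\ldots,d\}$ and pieces $R_1,\ldots,R_d$ of $D$ whose levels satisfy
\begin{equation}\label{conf}
l_1\le1,\qquad l_{j+1}\ge l_j+2\quad(1\le j<d).
\end{equation}
It is \emph{large at $x$} if $R_i$ is $f$-large at $x$ and all other $R_j$ are $g$-large at $x$.

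\begin{claim*}[1]
If $|Ef(x)|>\al$ and $|Eg(x)|>\be$, then some configuration for some $D\in\cD$ is large at $x$.
\end{claim*}

Let $D,A_1,\ldots,A_M$ be as in lemma \ref{select}. Then $D$ is $g$-large. By (P1) and the choice of $c$, each $A_j$ contains a $g$-large piece, and there is an $f$-large piece $R^*$, of level $l^*$, say.

The $M$ pieces found in the $A_j$ occupy at least $M/4=2d+4$ levels. Discard the levels $0,1,2,l^*-1,l^*,l^*+1$, and take every second one of the remaining levels. We obtain $d-1$ pieces which are $g$-large, and whose levels are at least $3$ and differ by at least $2$ from each other and from $l^*$.

(I) If $l^*\le1$, take $R^*$ and these $d-1$ pieces.

(II) If $l^*\ge2$, take $D$, $R^*$, and $d-2$ of these pieces.

In both cases, ordering by level gives a configuration that is large at $x$.

\begin{claim*}[2]
The set $X$ of points at which a given configuration is large satisfies
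\[
|X|\lesssim\al^{-\frac{d+1}2}\,\eta^{-\frac{d^2-1}2}\prod_{j=2}^d2^{-l_j/4}.
\]
\end{claim*}

Let $\rho=|D|$, and arrange $R_1,\ldots,R_d$ from left to right. Let $j\ge2$. By (P3), the interval $D^{(l_j)}$ contains $R_1$ and $R_j$ and meets none of $R_{j+1},\ldots,R_d$. So the neighbor of $R_j$ in the direction of $R_1$ is one of $R_1,\ldots,R_{j-1}$. By \eqref{conf}, this neighbor lies in $D^{(l_j-2)}$, whereas $R_j$ is disjoint from $D^{(l_j-1)}$. Their distance is thus at least $2^{l_j-2}\rho$. As $j$ runs from $2$ to $d$, this accounts for each of the $d-1$ gaps exactly once.

Let $f_i=f$ and $f_j=g$ for $j\ne i$. By lemma \ref{multi} and $l_1\le1$,
\[
\int\prod_{j=1}^d|E_{R_j}f_j|^{\frac{d+1}2}\,dx\lesssim\rho^{\frac{d-1}2}\prod_{j=2}^d(2^{l_j}\rho)^{\frac{d-1}2-\frac d2}=\prod_{j=2}^d2^{-l_j/2}.
\]
Since $\ep(d+1)/2=1/4$, on $X$ the integrand is
\[
\gtrsim\al^{\frac{d+1}2}\,\eta^{\frac{(d-1)(d+1)}2}\prod_{j=2}^d2^{-l_j/4}.
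\]
This proves claim (2).

For given $D$ and given levels there are at most $4^dd$ configurations. So the bounds in claim (2), summed over all configurations for $D$, add up to $\lesssim\al^{-(d+1)/2}\eta^{-(d^2-1)/2}$. Now use claim (1), the bound $\#\cD\le\eta^{-1}\|g\|_{L^1(\mu)}$, and $\be\lesssim\eta$.
\qed\end{demo}

\section{Restriction to convex curves}

\subsection{}\label{K}
Write $\|F\|_{L^{q,\infty}}=\sup_{\la>0}\la\,|\{|F|>\la\}|^{1/q}$. Let $K(\ga)\in[0,\infty]$ be the least constant such that \eqref{W} holds for all $f\in L^1(\mu_\ga)\cap L^{q_d}(\mu_\ga)$. If $F_n\to F$ pointwise, then Fatou's lemma gives
\begin{equation}\label{fatou}
\|F\|_{L^{q_d,\infty}}\le\liminf_n\|F_n\|_{L^{q_d,\infty}}.
\end{equation}
We shall use two simple facts.
\begin{enumerate}
\item[(1)] To bound $K(\ga)$, it suffices to consider bounded $f$ supported in compact subintervals. This follows from dominated convergence and \eqref{fatou}.
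\item[(2)] If finitely many points cut $I$ into intervals $I_1,\ldots,I_N$, then $K(\ga)\le N\max_jK(\ga|_{I_j})$. Indeed, $|E_\ga f|>\la$ implies $|E_\ga(f1_{I_j})|>\la/N$ for some $j$.
\end{enumerate}

\begin{theorem}\label{main}
Let $d\ge3$ and $q_d=(d^2+d+2)/2$. Let $I\subseteq\R$ be an open interval and let $\ga\in C^d(I,\R^d)$ be a convex curve. For all $f\in L^1(\mu_\ga)$ we have:
\begin{enumerate}
\item[(1)] $\|E_\ga f\|_{L^{q_d,\infty}(\R^d)}\le C_d\,\|f\|_{L^{q_d}(\mu_\ga)}$.
\item[(2)] If $q>q_d$ and $q=\frac{d(d+1)}2p'$, then $\|E_\ga f\|_{L^q(\R^d)}\le C_{d,q}\,\|f\|_{L^p(\mu_\ga)}$.
\end{enumerate}
The constants depend only on $d$, respectively on $d$ and $q$.
\end{theorem}

\begin{demo}{Proof}
Part (2) follows from (1) and the trivial bound $\|E_\ga f\|_{L^\infty}\le\|f\|_{L^1(\mu_\ga)}$, by the Marcinkiewicz interpolation theorem; note that $p<q_d<q$. We prove (1).

\begin{claim*}[3]
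$K(\ga)\lesssim1$ for each Chebyshev curve $\ga$.
\end{claim*}

By \ref{K}(1), we may assume that we are in the setting of \ref{setting}. By homogeneity, it suffices to show that $|\{|Ef|>3\}|\lesssim\int|f|^{q_d}\,d\mu$. For $n\in\Z$, let $f_n$ equal $f$ where $2^{n-1}<|f|\le2^n$, and $0$ elsewhere.

Suppose that $|Ef(x)|>3$. The numbers $s_n=|Ef_n(x)|$ have a finite sum, which exceeds $3$. Let $s_{n_0}$ be the largest of them. Since $\sum_{j\in\Z}(1+|j|)^{-2}<3$, there is a $j$, possibly $j=n_0$, with
\[
s_{n_0}\ge s_j>(1+|j-n_0|)^{-2}.
\]
So $x$ lies in one of the sets
\[
X_{n,k}=\big\{|Ef_{n-k}|>(1+k)^{-2},\ |Ef_n|>(1+k)^{-2}\big\},\qquad n\in\Z,\ k\ge0 .
\]
We apply proposition \ref{level} to the functions $2^{k-n}f_{n-k}$ and $2^{-n}f_n$, with $\al=2^{k-n}(1+k)^{-2}$ and $\be=2^{-n}(1+k)^{-2}$. Since $\frac{d+1}2+\frac{d^2+1}2=q_d$, we get
\begin{align*}
|X_{n,k}|&\lesssim(1+k)^{2q_d}\,2^{-k\frac{d+1}2}\,2^{n(q_d-1)}\int|f_n|\,d\mu\\
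&\lesssim(1+k)^{2q_d}\,2^{-k\frac{d+1}2}\int|f_n|^{q_d}\,d\mu .
\end{align*}
Summing over $k$ and $n$ proves claim (3).

Now let $\ga$ be convex, and let $f$ be bounded and supported in a compact interval $T\subseteq I$. Let $\ga_\ep$ be the curves from lemma \ref{approx}. By claim (3) and \ref{K}(2), $K(\ga_\ep)\lesssim1$, uniformly in $\ep$. Since $\ga_\ep\to\ga$ and $L_{\ga_\ep}\to L_\ga$ uniformly on $T$, we have $E_{\ga_\ep}f\to E_\ga f$ pointwise and $\|f\|_{L^{q_d}(\mu_{\ga_\ep})}\to\|f\|_{L^{q_d}(\mu_\ga)}$. So (1) follows from \eqref{fatou} and \ref{K}(1).
\qed\end{demo}

\begin{remark}
By duality, the theorem says that Schwartz functions $F$ on $\R^d$ satisfy
\[
\|\widehat F\circ\ga\|_{L^{q_d'}(\mu_\ga)}\lesssim\|F\|_{L^{q_d',1}(\R^d)},\qquad q_d'=\frac{d^2+d+2}{d^2+d},
\]
and $\|\widehat F\circ\ga\|_{L^{p'}(\mu_\ga)}\le C_{d,q}\|F\|_{L^{q'}(\R^d)}$ for $p,q$ as in (2).
\end{remark}

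\begin{examples}\label{sharp}
(1) The exponents in theorem \ref{main} are optimal. The moment curve $\ga(t)=(t,t^2,\ldots,t^d)$, $t\in\R$, is convex, and dilation in $t$ forces $q=\frac{d(d+1)}2p'$. Moreover, $E_\ga1_{[0,1]}\notin L^q(\R^d)$ for $q\le q_d$, see \cite{ACK04}. So the range in (2) cannot be enlarged, and $L^{q_d,\infty}$ cannot be replaced by $L^{q_d}$ in (1).

(2) Smoothness is no substitute for convexity. Following Sj\"olin \cite{Sjolin74}, consider
\[
\ga(t)=(t,t^2,\ldots,t^{d-1},\phi(t)),\qquad\phi(t)=e^{-1/t}\sin(t^{-2}),
\]
which extends to a $C^\infty$ curve on $[0,1]$. Let $S=[\tau,\tau+\tau^2]$ with $\tau>0$ small. Then $\ga(S)$ lies in a parallelepiped $\Pi$ of volume $|\Pi|\lesssim\tau^{d(d-1)}e^{-1/\tau}$. So $|E_\ga1_S|\ge\mu_\ga(S)/2$ on a set of measure $\gtrsim|\Pi|^{-1}$. Hence \eqref{W}, or \eqref{R} for a single $q<\infty$, would imply that $\mu_\ga(S)^{d(d+1)/2}/|\Pi|$ is bounded as $\tau\searrow0$.

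However, $L_\ga$ is a constant multiple of $\phi^{(d)}$, and $|\phi^{(d)}|\gtrsim\tau^{-3d}e^{-1/\tau}$ on a fixed proportion of $S$. Thus $\mu_\ga(S)^{d(d+1)/2}/|\Pi|\gtrsim\tau^{-d}$.
\end{examples}

\section{Restriction to definable curves}

\begin{theorem}\label{definable}
Let $d\ge3$, and let $(\ga_a)$ be a family of curves in $\R^d$ that is definable in an o-minimal structure on $(\R,+,\cdot)$. Then \eqref{W} and \eqref{R} hold for all $\ga_a$, with constants that do not depend on $a$.
\end{theorem}

\begin{demo}{Proof}
By lemma \ref{defcheb},a bounded number of points cuts $I_a$ into intervals on each of which either $\mu_{\ga_a}=0$ or $\ga_a$ is a Chebyshev curve, hence a convex $C^d$ curve (see \ref{convex}). So \eqref{W} follows from theorem \ref{main}(1) and \ref{K}(2). Interpolation gives \eqref{R}.
\qed\end{demo}

For polynomial curves the dependence on the degree is explicit.

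\begin{corollary}\label{poly}
Let $d\ge3$, and let $\ga:\R\to\R^d$ be a polynomial curve of degree at most $N$, where $N\ge1$. Then, for $f\in L^1(\mu_\ga)$,
\[
\|E_\ga f\|_{L^{q_d,\infty}(\R^d)}\le C_d\,N\,\|f\|_{L^{q_d}(\mu_\ga)}.
\]
\end{corollary}

\begin{demo}{Proof}
We may assume that $L_\ga$ is not the zero polynomial. By the proof of lemma \ref{defcheb}, none of the polynomials $L_k=W(\ga_1',\ldots,\ga_k')$ is then zero. Since $\deg L_k\le kN$, their real zeros cut $\R$ into at most $d^2N+1$ intervals. On each of them $\ga$ is a Chebyshev curve. Apply theorem \ref{main}(1) and \ref{K}(2).
\qed\end{demo}

\begin{examples}
The real exponential field is o-minimal, by Wilkie \cite{Wilkie96}. So theorem \ref{definable} covers the following curves.

(1) The curve $(e^{-1/t},e^{-1/t^2},\ldots,e^{-1/t^d})$, $t>0$, all of whose components are infinitely flat at $0$.

(2) Curves on $(0,\infty)$ whose components have the form $\sum_{j=1}^Nc_jt^{a_j}$, with arbitrary real coefficients and exponents. The constant in \eqref{W} depends only on $d$ and $N$.

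(3) Curves whose components are rational functions of degree at most $N$, on intervals without poles. Again the constant depends only on $d$ and $N$.
\end{examples}

\begin{remark}
Definability entered only through the decomposition into boundedly many convex or torsion-free arcs. We do not know whether \eqref{W} holds, with a constant depending only on $d$ and $N$, for all $C^d$ curves that meet each hyperplane at most $N$ times.
\end{remark}

\end{document}
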